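\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\aut}{aut}

\begin{document}

\title{Independent copies in the $H$-free process\\ and the size of the final graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that for every strictly $2$-balanced graph $H$ with $r$ vertices and $s$ edges, the $H$-free process on $n$ vertices ends, with high probability, in a graph of maximum degree $O(n^{1-(r-2)/(s-1)}(\log n)^{1/(s-1)})$. This proves a conjecture of Bohman and Keevash, and together with their lower bound it determines the order of the final number of edges. In particular, it settles the $K_r$-free process for every $r\ge 5$. The proof adapts Riordan's coupling of random cliques with a random hypergraph: suitably separated small subgraphs appear in the process at least as readily as if they were chosen independently, at the right density up to a constant factor.
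\end{abstract}

\section{Introduction and results}

Fix a graph $H$. The \emph{$H$-free process} starts with the empty graph $G_0$ on $[n]=\{1,\ldots,n\}$. A non-edge of $G_i$ is \emph{open} if adding it would not create a copy of $H$, and \emph{closed} otherwise. As long as there is an open pair, we choose one uniformly at random and add it to $G_i$ to form $G_{i+1}$. The process ends with a maximal $H$-free graph, which we denote by $G_\infty$. We write \emph{whp} for `with probability tending to $1$ as $n\to\infty$'.

The basic question, going back to Erd\H os, Suen and Winkler~\cite{ESW}, is how many edges $G_\infty$ typically has. It is usually asked for the following class of graphs, which includes all cycles, the complete graphs $K_r$ with $r\ge3$, and the complete bipartite graphs $K_{a,a}$ with $a\ge 2$. A graph $H$ with $r\ge 3$ vertices and $s\ge 3$ edges is \emph{strictly $2$-balanced} if
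\[
 \frac{e(K)-1}{|K|-2}<\frac{s-1}{r-2}
\]
for every proper subgraph $K$ of $H$ with $|K|\ge 3$ vertices. For such an $H$ we set
\[
 p=n^{-(r-2)/(s-1)}.
\]

After work on triangles in~\cite{ESW}, the question was answered up to logarithmic factors by Bollob\'as and Riordan~\cite{BR} for $K_4$ and $C_4$, and by Osthus and Taraz~\cite{OT} for all strictly $2$-balanced $H$. The upper bound in~\cite{OT} is that whp $\Delta(G_\infty)=O(np(\log n)^{1/(\Delta(H)-1)})$, where $\Delta$ denotes maximum degree. Bohman~\cite{Bohman} found the correct order for triangles. Bohman and Keevash~\cite{BK} then showed for all strictly $2$-balanced $H$ that whp the minimum degree of $G_\infty$ is $\Omega(np(\log n)^{1/(s-1)})$, and conjectured a matching upper bound on the maximum degree.

Their conjecture was proved for $K_4$ by Warnke~\cite{WarnkeK4} and by Wolfovitz~\cite{Wolfovitz}, for $C_4$ by Picollelli~\cite{PicC4}, and for all cycles by Warnke~\cite{WarnkeCl} and by Picollelli~\cite{PicCl}. As far as we know, for every other strictly $2$-balanced graph the bound of Osthus and Taraz has remained the best available. For $K_5$, for example, this places the exponent of the logarithm between $1/9$ and $1/3$. Our aim is to prove the conjecture in full.

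\begin{theorem}\label{th1}
Let $H$ be a strictly $2$-balanced graph with $r$ vertices and $s$ edges. There is a constant $C=C(H)$ such that whp the final graph of the $H$-free process satisfies
\[
 \Delta(G_\infty)\le C\, n^{1-\frac{r-2}{s-1}}(\log n)^{\frac{1}{s-1}}.
\]
\end{theorem}

With the lower bound from~\cite{BK}, this has the following consequence.

\begin{corollary}
For every strictly $2$-balanced $H$, whp every vertex of $G_\infty$ has degree $\Theta(np(\log n)^{1/(s-1)})$. In particular, for each $r\ge 3$ the $K_r$-free process whp ends with
\[
 \Theta\Bigl(n^{2-2/(r+1)}(\log n)^{1/(\binom r2-1)}\Bigr)
\]
edges.\qed
\end{corollary}

In fact, only the early part of the process needs to be random. After that the edges may be chosen by an adversary.

\begin{theorem}\label{th2}
Let $H\ne K_3$ be strictly $2$-balanced. For every sufficiently small constant $\mu>0$ there is a constant $C$ such that, with
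\[
 m=\bigl\lfloor \mu n^2p(\log n)^{1/(s-1)}\bigr\rfloor,
\]
whp every $H$-free graph on $[n]$ containing $G_m$ has maximum degree at most $Cnp(\log n)^{1/(s-1)}$.
\end{theorem}

As in the earlier upper bounds, we shall show that every large vertex set $U$ carries a copy of $H-w$, for a fixed vertex $w$ of $H$, in which the neighbours of $w$ lie in $U$. Then $U$ cannot be the neighbourhood of a vertex outside this copy. If the copies of $H-w$ in $G_m$ appeared independently, a union bound over $U$ would give exactly the conjectured result. The difficulty is their dependence, which is created by the whole history of the process.

Riordan~\cite{Riordan} dealt with a problem of this kind for cliques in the binomial random graph $G(n,p)$, by a method with roots in~\cite{BR}. He runs a sequence of tests whose conditional success probabilities can be bounded on a global event of high probability, and uses extra coin tosses to adjust these probabilities to values fixed in advance. The adjusted outcomes are independent, and they certify cliques in the original graph. We use the same idea here, in Theorem~\ref{thcouple}. In~\cite{Riordan} the conditional probabilities are bounded using Harris's inequality. Our events are not monotone, and instead we use the estimates of Bohman and Keevash.

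To prepare for the coupling we first reveal a random graph $\Gamma$, slightly denser than $G_m$, which whp contains $G_m$. Inside $\Gamma$ we select copies of $H-w$ so far apart that no single step of the process affects two of them. This selection is a problem about a binomial random graph, and involves no dynamics. The description of the process by birth times that we use appears in~\cite{ESW,BR,OT}. We also use the deletion lemma of R\"odl and Ruci\'nski~\cite{RR}; the deletion method, and a preliminary splitting of $U$ to deal with large neighbourhoods, were used for this problem by Warnke~\cite{WarnkeK4,WarnkeCl}.

In Section~\ref{sec_prelim} we state the result that we need from~\cite{BK}, and introduce $\Gamma$. The coupling is constructed in Section~\ref{sec_couple}, and the copies to which it will be applied are found in Section~\ref{sec_sep}. Theorems~\ref{th1} and~\ref{th2} are proved in Section~\ref{sec_proof}, and Section~\ref{sec_q} contains some open questions.

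\section{Preliminaries}\label{sec_prelim}

From now on $H\ne K_3$ is strictly $2$-balanced, so $r\ge 4$, and $n$ is sufficiently large. We often identify a graph with its set of edges. It is well known and easy to check that $H$ has minimum degree at least $2$.

For a subgraph $K$ of $H$, let $\phi(K)=n^{|K|}p^{e(K)}$. Then $\phi(H)=n^2p$, and there is a constant $\delta=\delta(H)>0$ such that
\begin{equation}\label{bal}
 \phi(K)\ge n^{2+\delta}p\qquad\text{whenever $K\subsetneq H$ and $|K|\ge 3$.}
\end{equation}
In particular, $\phi(K)\ge n^2p$ for every $K\subseteq H$ with $|K|\ge 2$. Applying \eqref{bal} to a path with two edges, and to $H$ with an edge deleted, gives
\begin{equation}\label{prange}
 np\ge n^\delta\qquad\text{and}\qquad p\le n^{-\delta}.
\end{equation}

Let $O_i$ be the set of open pairs of $G_i$. For $f\in O_i$, let $C_i(f)$ be the set of pairs $g\in O_i\setminus\{f\}$ such that $G_i+f+g$ contains a copy of $H$. Such a copy must use both $f$ and $g$. Thus $C_i(f)$ is the set of choices for the next edge that would close $f$. Set
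\[
 q(t)=\exp\left(-\frac{2s}{\aut(H)}(2t)^{s-1}\right)
 \quad\text{and}\quad
 \kappa(t)=-\frac{q'(t)}{q(t)}=\frac{4s(s-1)}{\aut(H)}(2t)^{s-2}.
\]
Given $\mu>0$, let $t_*=\mu(\log n)^{1/(s-1)}$ and $m=\lfloor t_*n^2p\rfloor$. The following is a weak form of Theorem~1.4 and Corollary~6.2 of~\cite{BK}, written for unordered pairs.

\begin{theorem}[\cite{BK}]\label{BKthm}
There are constants $\mu_0,\eta>0$, depending on $H$, such that if $0<\mu\le\mu_0$ then whp the following hold for all $0\le i\le m$, where $t=i/(n^2p)$.
\begin{itemize}
\item[(i)] $|O_i|=(1\pm n^{-\eta})q(t)n^2/2$.
\item[(ii)] $|C_i(f)|\le(\kappa(t)+n^{-\eta})q(t)/(2p)$ for every $f\in O_i$.
\item[(iii)] Every vertex of $G_i$ has degree $(2t\pm n^{-\eta})np$.\qed
\end{itemize}
\end{theorem}

Fix a constant $\eps>0$ that is sufficiently small in terms of $H$ and $\delta$. The implicit constant in an expression $n^{O(\eps)}$ will depend only on $H$. Then fix any $0<\mu\le\mu_0$ small enough that
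\begin{equation}\label{qmin}
 q(t_*)\ge n^{-\eps/4}.
\end{equation}

Give the pairs of $[n]$ independent \emph{birth times}, uniform on $[0,1]$. We realize the process by letting $e_i$, the edge added at step $i$, be the pair in $O_{i-1}$ with the smallest birth time. Write $\tau_i$ for this birth time, with $\tau_0=0$. Given $e_1,\tau_1,\ldots,e_i,\tau_i$, the birth times of the pairs in $O_i$ are independent and uniform on $(\tau_i,1]$, so this is indeed the $H$-free process. Let
\[
 \rho=n^\eps p,
\]
and let $\Gamma$ be the graph of all pairs with birth time at most $\rho$. It has the distribution of $G(n,\rho)$. By symmetry, given $\Gamma$ and $e_1,\ldots,e_{i-1}$, the edge $e_i$ is uniform on $O_{i-1}\cap\Gamma$ whenever this set is non-empty.

It will be convenient to attach an artificial time to each step. Let $x_1<x_2<\cdots$ be the points of a Poisson process of rate $n^2p$ on $[0,\infty)$, independent of the birth times. Define
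\[
 a(x)=\frac{1}{n^\eps q(x)}\qquad\text{and}\qquad b(x)=\kappa(x)+\frac1{t_*}.
\]
We call step $i$ \emph{regular} if $O_{i-1}\cap\Gamma\ne\emptyset$ and
\begin{equation}\label{reg}
 \frac{1}{|O_{i-1}\cap\Gamma|}\ge\frac{a(x_i)}{n^2p},
 \qquad
 \frac{|C_{i-1}(f)\cap\Gamma|}{|O_{i-1}\cap\Gamma|}\le\frac{b(x_i)}{n^2p}
 \quad\text{for all }f\in O_{i-1}.
\end{equation}
Whether this holds is determined by $\Gamma$, $x_i$ and $G_{i-1}$. Let $\cE$ be the event that steps $1,\ldots,m$ are all regular, that $x_m>t_*/2$, and that $\Delta(G_m)\le 3npt_*$. Note that $\cE$ implies $G_m\subseteq\Gamma$.

\begin{lemma}\label{lE}
The event $\cE$ holds whp.
\end{lemma}
\begin{proof}
Given the history $e_1,\tau_1,\ldots,e_i,\tau_i$, the expectation of $\tau_{i+1}-\tau_i$ is at most $1/|O_i|$. Hence the sum of these increments, over those $i<m$ for which Theorem~\ref{BKthm}(i) holds, has expectation at most
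\[
 \frac{3m}{q(t_*)n^2}\le 3t_*n^{\eps/4}p=o(n^{\eps/2}p).
\]
It follows that whp $\tau_m\le n^{-\eps/2}\rho$.

Fix $i<m$, put $t=i/(n^2p)$, and condition on a history up to step $i$ for which $\tau_i\le n^{-\eps/2}\rho$ and Theorem~\ref{BKthm}(i) and~(ii) hold. The pairs in $O_i$ lie in $\Gamma$ independently, each with probability $(\rho-\tau_i)/(1-\tau_i)$, which is between $(1-n^{-\eps/2})\rho$ and $\rho$. We have $\kappa(t)=O(\log n)$ and $q(t)n^\eps\ge n^{3\eps/4}$. So by the Chernoff bound, with conditional probability $1-n^{-\omega(1)}$,
\[
 |O_i\cap\Gamma|=\bigl(1\pm n^{-\Omega(1)}\bigr)\rho q(t)n^2/2
\]
and, for all $f\in O_i$,
\[
 |C_i(f)\cap\Gamma|\le\bigl(\kappa(t)+n^{-\eta}+n^{-\eps/4}\bigr)q(t)n^\eps/2.
\]
Thus whp, for all $i<m$ and $f\in O_i$,
\[
 \frac1{|O_i\cap\Gamma|}=\frac{(2+o(1))a(t)}{n^2p}
 \qquad\text{and}\qquad
 \frac{|C_i(f)\cap\Gamma|}{|O_i\cap\Gamma|}\le\frac{\kappa(t)+n^{-\Omega(1)}}{n^2p}.
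\]
By Kolmogorov's inequality, whp $|x_{i+1}-i/(n^2p)|\le n^{-1/3}$ for all $i<m$. Changing $t$ by at most $n^{-1/3}$ changes $\log a(t)$ and $\kappa(t)$ by $O(n^{-1/3}\log n)$, so \eqref{reg} follows, as does $x_m>t_*/2$. The degree bound is given by Theorem~\ref{BKthm}(iii).
\end{proof}

We shall also need some crude upper bounds on subgraph counts in $\Gamma$.

\begin{lemma}\label{lT}
Whp $\Gamma$ has the following properties.
\begin{itemize}
\item[(T1)] For each spanning subgraph $K$ of $H$ and each pair $g$, there are at most $n^{(s+1)\eps}p^{e(K)-s}$ injections $\sigma:V(H)\to[n]$ with $g\in\sigma(K)\subseteq\Gamma$.
\item[(T2)] Every vertex has degree at most $2n\rho$, and any two vertices have at most $2n\rho^2+\log^2n$ common neighbours.
\end{itemize}
\end{lemma}
\begin{proof}
Property (T2) follows from the Chernoff bound. For (T1), fix an edge of $K$ and a bijection from its ends to the ends of $g$. Let $Z$ count the injections extending this bijection that map all other edges of $K$ into $\Gamma$. Put $\ell=\lceil\log n\rceil$, and expand $\E Z^\ell$ as a sum over sequences $\sigma_1,\ldots,\sigma_\ell$.

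Given $\sigma_1,\ldots,\sigma_{j-1}$, let $Y$ be the union of $g$ and their images, so $|Y|\le\ell r$. Let $K'$ be the subgraph of $K$ induced by $\sigma_j^{-1}(Y)$; it contains the fixed edge. For given $K'$ there are at most $(\ell r)^rn^{r-|K'|}$ choices for $\sigma_j$, and each requires at least $e(K)-e(K')$ new edges of $\Gamma$. The $j$th injection therefore contributes a factor of at most
\[
 \sum_{K'}(\ell r)^rn^{s\eps}\frac{\phi(K)}{\phi(K')}
 \le(2\ell r)^rn^{s\eps}\frac{\phi(K)}{n^2p}
 =(2\ell r)^rn^{s\eps}p^{e(K)-s}.
\]
By Markov's inequality, $Z$ exceeds $e^3$ times this quantity with probability at most $n^{-3}$. A union bound completes the proof.
\end{proof}

\section{The coupling}\label{sec_couple}

For a graph $\Gamma'$ and a set $S$ of its edges, let $N_{\Gamma'}(S)$ consist of $S$ and the edges of all copies of $H$ in $\Gamma'$ that have an edge in $S$.

\begin{definition}
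Subgraphs $F_1,\ldots,F_N$ of $\Gamma'$ are \emph{separated in $\Gamma'$} if no copy of $H$ in $\Gamma'$ contains two edges of the same $F_j$, and the sets $N_{\Gamma'}(F_j)$ are pairwise disjoint.
\end{definition}

The graph $G_m$ contains a proportion of about $2t_*n^{-\eps}$ of the edges of $\Gamma$. The next result says that, on a separated family, it contains a binomial random set of comparable density. In the application we shall have to disregard a small set $X$ of pairs, so we allow for this in the statement.

\begin{theorem}\label{thcouple}
Condition on $\Gamma$. Let $X$ be a set of pairs, and let $F_1,\ldots,F_N$ be graphs with $k$ edges each that are separated in $\Gamma\setminus X$, where $kN\le n^2p/\log^2n$. For some $\pi\ge t_*n^{-\eps}/4$, the process can be coupled with a random set $I\subseteq[N]$, containing each index independently with probability $\pi^k$, so that
\[
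 \text{if $\cE$ holds and $G_m\cap X=\emptyset$, then $F_j\subseteq G_m$ for all $j\in I$.}
\]
\end{theorem}

Let $S=\bigcup_jF_j$, and fix an order on $S$. For each $f\in S$ we have two \emph{labels}, $f^+$ and $f^-$. At each step $i$ with $x_i\le t_*/2$ we shall issue at most one label. Roughly speaking, $f^+$ certifies that $f$ has been added, while $f^-$ warns that it may have been closed. We arrange that, whatever has happened earlier, each label $f^+$ is issued with probability exactly
\[
 a_i=\frac{a(x_i)}{n^2p},
\]
and each label $f^-$ with probability exactly
\[
 b_i=\frac{b(x_i)}{n^2p}.
\]
Since $a(x_i)\le1$ by \eqref{qmin}, and $b(x_i)=O(\log n)$, we have
\begin{equation}\label{room}
 |S|(a_i+b_i)\le 1.
\end{equation}

Call step $i$ \emph{active} if steps $1,\ldots,i$ are regular and $G_{i-1}\cap X=\emptyset$. In this case $G_{i-1}\subseteq\Gamma\setminus X$. At an active step, for each $f\in S\cap O_{i-1}$ we consider two events. Let $A_f$ be the event that $e_i=f$. With $F_j$ the member of our family containing $f$, let $B_f$ be the event that $e_i\notin X$ and that $f$ is the first, in our order, of the edges of $F_j$ closed by the addition of $e_i$.

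These events are pairwise disjoint. Indeed, if $B_f$ holds then $G_{i-1}+e_i+f$ contains a copy of $H$ using both $e_i$ and $f$, and this copy lies in $\Gamma\setminus X$. Since the family is separated, it follows that $e_i\in N_{\Gamma\setminus X}(F_j)\setminus F_j$. So events belonging to different $F_j$ are disjoint, no $A_{f'}$ with $f'\in F_j$ meets $B_f$, and the remaining cases are clear from the definitions.

\begin{algorithm}\label{alg}
For each $i$ with $x_i\le t_*/2$ in turn, proceed as follows. All probabilities are conditional on $\Gamma$, the Poisson points, and the edges and labels from earlier steps. All coins are new.

If step $i$ is not active, issue a label (or no label) with the prescribed probabilities, independently of the process.

If step $i$ is active, reveal $e_i$. If $A_f$ holds for some $f$, issue $f^+$ with probability $a_i/\Pr(A_f)$. If $B_f$ holds for some $f$, issue $f^-$.

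If at an active step no label has yet been issued, make a further random choice. Choose its distribution so that, overall, $f^-$ has probability $b_i$ for every $f\in S$, and $f^+$ has probability $a_i$ for every $f\in S\setminus O_{i-1}$. This choice never issues $f^+$ for an open pair $f$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thcouple}]
At an active step, $e_i$ is uniform on $O_{i-1}\cap\Gamma$, so \eqref{reg} gives $\Pr(A_f)\ge a_i$ and $\Pr(B_f)\le b_i$. Thus the coin used when $A_f$ holds is well defined, and no label has more than its prescribed probability before the final choice. By \eqref{room}, the probability that no label has been issued is at least the sum of the shortfalls. So the final choice is also well defined.

Given the Poisson points, the outcome of step $i$ of Algorithm~\ref{alg} has a distribution that depends only on $x_i$, and not on the earlier outcomes. By the marking theorem for Poisson processes (see~\cite{Kingman}), the sets of times at which the $2|S|$ different labels are issued are therefore independent Poisson processes on $[0,t_*/2]$. They have intensity $a(x)$ for each $f^+$, and $b(x)$ for each $f^-$.

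Say that $f$ \emph{succeeds} if $f^+$ is issued at some time, and $f^-$ has not been issued before the first such time. The edges of $S$ succeed independently, each with probability
\[
 \pi=\int_0^{t_*/2}a(x)\exp\left(-\int_0^x\bigl(a(y)+b(y)\bigr)\,dy\right)dx.
\]
For $x\le t_*/2$ we have $\int_0^xa\le t_*n^{-3\eps/4}=o(1)$ and $\exp(-\int_0^xb)\ge e^{-1/2}q(x)$. Since $a(x)q(x)=n^{-\eps}$, it follows that $\pi\ge t_*n^{-\eps}/4$. Let $I$ be the set of $j$ for which every edge of $F_j$ succeeds. Then $I$ has the required distribution.

Suppose that $\cE$ holds, that $G_m\cap X=\emptyset$, and that $j\in I$. All steps of the algorithm are then active, and are among the first $m$ steps of the process. If one of these steps closes an edge of $F_j$, then $B_f$ holds at that step for some $f\in F_j$, and $f^-$ is issued. Until then $f$ was open, so $f^+$ cannot have been issued earlier: for an open pair this happens only when the pair is added. This contradicts the success of $f$.

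Hence no edge of $F_j$ is closed while the algorithm runs. When the label $f^+$ is issued for an edge $f\in F_j$, either $f$ has already been added, or it is open and is added at that step. Thus $F_j\subseteq G_m$.
\end{proof}

\section{Finding separated copies}\label{sec_sep}

This section concerns only the random graph $\Gamma$. Fix a vertex $w$ of $H$. Let $W$ be its set of neighbours, let $d=|W|\ge 2$, and let $F=H-w$. The graph $F$ has no isolated vertices, and it has $k=s-d\ge2$ edges since $r\ge4$. Let $\gamma\ge3$ be a large constant, to be chosen in Section~\ref{sec_proof}, and put
\[
 u=\lceil\gamma npt_*\rceil=n^{1+o(1)}p.
\]

\begin{definition}
A \emph{frame} consists of a vertex $v\in[n]$, disjoint sets $V_y\subseteq[n]\setminus\{v\}$ of size $u$ for $y\in W$, and a set $X$ of at most $du$ pairs. We call these sets $V_y$ \emph{small}. The frame \emph{suits} $\Gamma$ if, in the graph $\Gamma\setminus X$, each vertex with neighbours in two different small sets has at most $un^{-\delta/4}$ neighbours in every small set.
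\end{definition}

There are at most $n^{4du}$ frames. Given a frame, choose by some fixed rule further sets $V_y$ of size $\lfloor n/(2r)\rfloor$, one for each $y\in V(F)\setminus W$, so that all the sets $V_y$ are disjoint and avoid $v$. A \emph{candidate} is a copy of $F$ in $K_n$ in which each vertex $y$ is mapped into $V_y$.

For a subgraph $J$ of $F$, put $M_J=\prod_{y\in V(J)}|V_y|$. There are $M=M_F$ candidates, and the expected number of them in $\Gamma$ is $\nu=M\rho^k$. Since $n^{r-2}p^{s-1}=1$, we have $\nu=\Theta(u(u/np)^{d-1}n^{k\eps})$, so
\begin{equation}\label{nu}
 un^\eps\le\nu\le n^{1+O(\eps)}p.
\end{equation}

Let $J$ be a subgraph of $F$ with $1\le e(J)<k$, having $j$ vertices in $W$. Adding $w$ and its $j$ edges to $V(J)$ gives a proper subgraph $J^+$ of $H$ with at least three vertices. Hence, by \eqref{bal},
\begin{equation}\label{key}
 M_Jp^{e(J)}=\Omega\bigl(\phi(J)p^j\bigr)=\Omega\bigl(\phi(J^+)/n\bigr)=\Omega\bigl(n^{1+\delta}p\bigr).
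\end{equation}
Taking $J$ to be a single edge, which is allowed since $k\ge2$, we see that
\begin{equation}\label{pair}
 \text{each pair is an edge of at most $O(n^{-1-\delta})M$ candidates.}
\end{equation}

We start by finding many edge-disjoint candidates in $\Gamma$. Put $N=\lfloor\nu/40\rfloor$.

\begin{lemma}\label{ldisj}
For each frame, with probability at least $1-e^{-\nu/2}$ the graph $\Gamma\setminus X$ contains $2N$ edge-disjoint candidates.
\end{lemma}
\begin{proof}
Let $\Delta_*$ be the expected number of ordered pairs of distinct candidates in $\Gamma$ that share an edge. Summing over the subgraph $J$ of $F$ formed by the shared edges, and using \eqref{nu} and \eqref{key}, we have
\[
 \Delta_*\le\sum_J\frac{\nu^2}{M_J\rho^{e(J)}}\le\nu n^{-\delta+O(\eps)}=o(\nu).
\]
Fix a family $\cD$ of $j\le\nu/20$ edge-disjoint candidates. By \eqref{nu} and \eqref{pair}, all but $o(M)$ candidates are edge-disjoint from both $X$ and $\bigcup\cD$. By Janson's inequality (see~\cite[Theorem 2.18]{JLR}), the probability that none of these lies in $\Gamma$ is at most $\exp(-(1-o(1))\nu+\Delta_*)\le e^{-0.9\nu}$. This event is independent of the event $\bigcup\cD\subseteq\Gamma$. So the probability that $\Gamma\setminus X$ has a maximal edge-disjoint family of at most $\nu/20$ candidates is at most
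\[
 e^{-0.9\nu}\sum_{j\le\nu/20}\frac{\nu^j}{j!}\le e^{-0.9\nu}(20e)^{\nu/20}\le e^{-\nu/2}.\qedhere
\]
\end{proof}

Next we consider how a copy of $H$ can contain several edges of one candidate. An \emph{overlap type} is a subgraph $J$ of $F$, with at least two edges and no isolated vertices, together with an embedding $\iota$ of $J$ into $H$. Let $K$ be the spanning subgraph of $H$ obtained by deleting the edges of $\iota(J)$. An \emph{extension} of this type in a graph $\Gamma'$ is an injection $\sigma:V(H)\to[n]$ such that $\sigma(K)\subseteq\Gamma'$ and $\sigma(\iota(y))\in V_y$ for all $y\in V(J)$. The expected number of extensions in $\Gamma$ is at most
\begin{equation}\label{Lambda}
 \Lambda_J=M_Jn^{r-|J|}\rho^{s-e(J)}\le M_Jn^{s\eps}\frac{\phi(H)}{\phi(J)}\le M_Jn^{-\delta+s\eps},
\end{equation}
where we used \eqref{bal}. The actual number may be much larger for some frames, but the excess can be removed by deleting a few edges. Put $L=u\lceil\log n\rceil^2$.

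\begin{lemma}\label{ldel}
Whp $\Gamma$ has the following property.
\begin{itemize}
\item[(T3)] For every frame and every overlap type, there is a set $D$ of at most $sL$ edges such that $\Gamma\setminus D$ has at most $2\Lambda_J$ extensions of that type.
\end{itemize}
\end{lemma}
\begin{proof}
This is the argument of R\"odl and Ruci\'nski~\cite{RR}. If there is no such $D$, then by choosing greedily we obtain more than $(2\Lambda_J)^L$ sequences of $L$ extensions whose edge sets $\sigma(K)$ are pairwise disjoint. The expected number of such sequences is at most $\Lambda_J^L$, so this has probability at most $2^{-L}$. There are $O(n^{4du})=o(2^L)$ choices for the frame and the type.
\end{proof}

Call $\Gamma$ \emph{typical} if it satisfies (T1), (T2) and (T3).

Let $\Gamma_0$ be a graph and let $S\subseteq\Gamma_0$. A candidate $F'$ that is edge-disjoint from $\Gamma_0$ is \emph{bad for $(\Gamma_0,S)$} if $\Gamma_0\cup F'$ contains a copy of $H$ that has either
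\begin{itemize}
\item[(a)] at least two edges in $F'$, or
\item[(b)] exactly one edge in $F'$, and at least one edge in $N_{\Gamma_0}(S)$.
\end{itemize}
The next lemma is deterministic.

\begin{lemma}\label{lbad}
Suppose that $\Gamma$ is typical and that the frame suits $\Gamma$. If $S\subseteq\Gamma_0\subseteq\Gamma\setminus X$ and $|S|\le k\nu$, then at most $n^{-\delta/5}M$ candidates are bad for $(\Gamma_0,S)$.
\end{lemma}
\begin{proof}
We bound the proportion of all candidates that are bad in each possible way.

First consider (b). By (T1) with $K=H$, and by \eqref{nu}, we have $|N_{\Gamma_0}(S)|\le n^{1+O(\eps)}p$. By (T1) with $K$ equal to $H$ minus an edge, for each edge $g$ of $\Gamma_0$ there are at most $n^{O(\eps)}/p$ pairs $f\notin\Gamma_0$ such that some copy of $H$ in $\Gamma_0+f$ uses both $f$ and $g$. So a candidate satisfying (b) contains one of a fixed set of at most $n^{1+O(\eps)}$ pairs. By \eqref{pair}, the proportion of such candidates is at most $n^{-\delta+O(\eps)}$.

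Now suppose that $F'$ satisfies (a). The edges that $F'$ shares with the copy of $H$ determine an overlap type $(J,\iota)$, and an extension $\sigma$ of this type in $\Gamma_0$, such that $F'$ maps each $y\in V(J)$ to $\sigma(\iota(y))$. There are $O(1)$ types, so we may fix one. Each extension accounts for a proportion $1/M_J$ of the candidates. Let $D$ be given by (T3), so $|D|\le n^{o(1)}u$. By \eqref{Lambda}, the extensions using no edge of $D$ account for a proportion at most $2n^{-\delta+s\eps}$.

It remains to consider extensions using an edge $g\in D$. If $J\ne F$, then by (T1) there are at most $|D|n^{O(\eps)}p^{-e(J)}$ of these. By \eqref{key}, they account for a proportion at most
\[
 \frac{n^{1+O(\eps)}p}{M_Jp^{e(J)}}\le n^{-\delta+O(\eps)}.
\]

Finally, suppose that $J=F$. Then the copy of $H$ has exactly one vertex $z$ outside $F'$, and $z$ is joined in $\Gamma_0$ to at least two vertices of $F'$. A given pair $g$ has both ends in a proportion $O(1/u^2)$ of the candidates, so the case in which $g$ joins two vertices of $F'$ contributes $O(|D|/u^2)\le n^{-\delta+o(1)}$.

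Otherwise $g$ joins $z$ to the vertex of $F'$ in some $V_y$, and $z$ is also adjacent in $\Gamma_0$ to the vertex of $F'$ in some $V_{y'}$ with $y'\ne y$. Given $g$, its end $z$, and $y$ and $y'$, the proportion of candidates for which this happens is at most
\begin{equation}\label{star}
 \frac{d_{\Gamma_0}(z,V_{y'})}{|V_y||V_{y'}|},
\end{equation}
where the numerator is the number of neighbours of $z$ in $V_{y'}$. If one of $V_y$ and $V_{y'}$ is not small, then by (T2) and \eqref{prange} the quantity \eqref{star} is $O(\rho/u)=O(n^{-\delta+\eps}/u)$. If both are small, then $z$ has neighbours in two small sets, and since the frame suits $\Gamma$, the quantity \eqref{star} is at most $n^{-\delta/4}/u$. Summing over $g\in D$ gives a proportion at most $n^{-\delta/4+o(1)}$.

As $\eps$ is small, the sum of all these contributions is at most $n^{-\delta/5}$.
\end{proof}

Lemma~\ref{lbad} concerns all candidates, whereas we need to know about those that are present in $\Gamma$. We pass from one to the other by removing the bad candidates from $\Gamma$ and counting the ways of putting them back.

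\begin{lemma}\label{lsep}
Whp $\Gamma$ is typical and, for every frame that suits $\Gamma$, there are $N$ candidates that are separated in $\Gamma\setminus X$.
\end{lemma}
\begin{proof}
Fix a frame, and write $\Gamma'=\Gamma\setminus X$. Let $\cZ$ be the set of graphs $\Gamma_0$, disjoint from $X$, such that for every $S\subseteq\Gamma_0$ with $|S|\le k\nu$ at most $n^{-\delta/5}M$ candidates are bad for $(\Gamma_0,S)$.

Suppose that $\Gamma$ is typical, that the frame suits $\Gamma$, and that $\Gamma'$ contains a family $\cD$ of $2N$ edge-disjoint candidates, but no $N$ separated ones. Let $\cS$ be a maximal subfamily of $\cD$ that is separated in $\Gamma'$, so $|\cS|<N$, and put $S=\bigcup\cS$. By maximality, each $F'\in\cD\setminus\cS$ has a \emph{witness} in $\Gamma'$ of one of the following kinds:
\begin{itemize}
\item a copy of $H$ with two edges in $F'$;
\item a copy of $H$ with an edge in $F'$ and an edge in $S$;
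\item two copies of $H$ sharing an edge, the first with an edge in $F'$, and the second with an edge in $S$ but none in $F'$.
\end{itemize}
Choose one witness for each $F'$. It has at most $2s$ edges, so it shares edges with at most $2s$ members of $\cD$. Join two members of $\cD\setminus\cS$ if the witness of one uses an edge of the other. The resulting graph has at least $N$ vertices and average degree at most $4s$, so it has an independent set $\cB$ of size
\[
 h=\lceil N/(4s+1)\rceil=\Theta(\nu).
\]
Let $\Gamma_0=\Gamma'\setminus\bigcup\cB$. Then $S\subseteq\Gamma_0$, and the witness of each $F'\in\cB$ lies in $\Gamma_0\cup F'$. Hence every member of $\cB$ is bad for $(\Gamma_0,S)$. Also, $\Gamma_0\in\cZ$ by Lemma~\ref{lbad}.

We bound the probability that such a triple $(\Gamma_0,\cS,\cB)$ exists. For given $\Gamma_0\in\cZ$ and $\cS$, there are at most $(n^{-\delta/5}M)^h/h!$ choices for $\cB$, and for each of them
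\[
 \Pr\Bigl(\Gamma'=\Gamma_0\cup\bigcup\cB\Bigr)=\Pr(\Gamma'=\Gamma_0)\left(\frac{\rho}{1-\rho}\right)^{kh}\le\Pr(\Gamma'=\Gamma_0)(2\rho^k)^h.
\]
The sum of $\Pr(\Gamma'=\Gamma_0)$ over all $\Gamma_0$ and $\cS$ is at most the expected number of families of edge-disjoint candidates in $\Gamma'$, which is at most $\sum_j\nu^j/j!=e^\nu$. Thus the probability in question is at most
\[
 e^\nu\frac{(2n^{-\delta/5}\nu)^h}{h!}\le e^\nu\left(\frac{2e\nu}{hn^{\delta/5}}\right)^h=e^{-\Omega(\nu\log n)}.
\]
By \eqref{nu}, both this bound and the failure probability in Lemma~\ref{ldisj} are $o(n^{-4du})$. The result follows from a union bound over all frames, together with Lemmas~\ref{lT} and~\ref{ldel}.
\end{proof}

\section{Proof of Theorems~\ref{th1} and~\ref{th2}}\label{sec_proof}

It remains to find a frame inside any large neighbourhood. Some vertices may have very many $\Gamma$-neighbours there, and this is why we need the set $X$: we disregard those of their edges that the process has not used.

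\begin{lemma}\label{lframe}
Suppose that $\Gamma$ is typical and that $\cE$ holds. Let $v\in[n]$, and let $U\subseteq[n]\setminus\{v\}$ have size $3du$. Then there is a frame with vertex $v$ that suits $\Gamma$, whose small sets are contained in $U$, and for which $G_m\cap X=\emptyset$.
\end{lemma}
\begin{proof}
Call a vertex \emph{heavy} if it has more than $un^{-\delta/4}$ neighbours in $U$ in the graph $\Gamma$. By (T2) and \eqref{prange}, any two vertices have at most $un^{-\delta+O(\eps)}$ common neighbours in $\Gamma$. If there were $\ell=\lceil6dn^{\delta/4}\rceil$ heavy vertices, then their neighbourhoods would cover at least
\[
 \ell un^{-\delta/4}-\ell^2un^{-\delta+O(\eps)}\ge6du-o(u)
\]
vertices of $U$, which is impossible. So there are fewer than $\ell$ heavy vertices. It follows that only $o(u)$ vertices of $U$ are adjacent in $\Gamma$ to two or more heavy vertices. Delete these from $U$, obtaining a set $U'$ of size at least $2du$.

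For each heavy vertex $z$, consider the set of its $G_m$-neighbours in $U'$. These sets are disjoint, since $G_m\subseteq\Gamma$, and each has size at most $3npt_*\le u$. Together with singletons they partition $U'$ into classes of size at most $u$. Taking whole classes greedily, we can form $d$ disjoint groups, each of size at least $u$ and less than $2u$. Choose the small sets $V_y$ to be $u$-element subsets of these groups, one from each.

Let $X$ be the set of edges of $\Gamma\setminus G_m$ that join a heavy vertex to a vertex in a small set. Each vertex of $U'$ has at most one heavy neighbour in $\Gamma$, so $|X|\le du$. In $\Gamma\setminus X$, a heavy vertex has neighbours in at most one small set. Every other vertex has at most $un^{-\delta/4}$ neighbours in $U$. Thus the frame suits $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Condition on an outcome for $\Gamma$ satisfying the conclusion of Lemma~\ref{lsep}. For each frame that suits $\Gamma$, fix $N$ candidates $F_1,\ldots,F_N$ separated in $\Gamma\setminus X$. Say that the frame \emph{fails} if $\cE$ holds, $G_m\cap X=\emptyset$, and no $F_j$ is contained in $G_m$.

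By \eqref{nu} we have $kN\le n^2p/\log^2n$, so Theorem~\ref{thcouple} applies. A frame can fail only if the corresponding set $I$ is empty, which has probability $(1-\pi^k)^N\le\exp(-N\pi^k)$. Now $\rho\pi\ge pt_*/4$ and $k=s-d$. So, for a constant $c>0$ depending only on $H$,
\begin{align*}
 N\pi^k\ge\frac{M(\rho\pi)^k}{50}
 &\ge c\,u\,(\gamma npt_*)^{d-1}\,n^{r-1-d}\,(pt_*)^{s-d}\\
 &=c\gamma^{d-1}u\,n^{r-2}p^{s-1}t_*^{s-1}
 =c\gamma^{d-1}\mu^{s-1}u\log n.
\end{align*}
Since $d\ge2$, we may choose the constant $\gamma\ge 3$ so that this is at least $5du\log n$. There are at most $n^{4du}$ frames, so with conditional probability $1-o(1)$ no frame that suits $\Gamma$ fails.

By Lemmas~\ref{lE} and~\ref{lsep}, we conclude that whp $\Gamma$ is typical, $\cE$ holds, and no frame that suits $\Gamma$ fails. Suppose that this is so, and let $G\supseteq G_m$ be a graph on $[n]$ with a vertex $v$ of degree at least $3du$. Apply Lemma~\ref{lframe} to $v$ and a set $U$ of $3du$ of its neighbours in $G$. The resulting frame does not fail, so one of its candidates is contained in $G_m$. This is a copy of $H-w$ that avoids $v$, and in which the neighbours of $w$ lie in $U$. Mapping $w$ to $v$ gives a copy of $H$ in $G$. Hence every $H$-free graph on $[n]$ containing $G_m$ has maximum degree less than $3du=O(np(\log n)^{1/(s-1)})$.
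\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
For $H\ne K_3$, apply Theorem~\ref{th2} to $G_\infty$. For $H=K_3$, Bohman~\cite{Bohman} proved that whp the independence number of $G_\infty$ is $O(\sqrt{n\log n})$, and every neighbourhood in a triangle-free graph is an independent set.
\end{proof}

\begin{remark}
Our argument does not itself cover the triangle. There $F$ is a single edge, and \eqref{pair} fails: a set of $u$ vertices spans only $n^{1+o(1)}$ pairs, too few for the treatment of case~(b) in Lemma~\ref{lbad}.
\end{remark}

\section{Open questions}\label{sec_q}

The most obvious remaining question is the value of the constant. It is natural to guess that $|O_i|$ follows the curve in Theorem~\ref{BKthm} until it is comparable to the number of edges already present, that is, until $q(t)=p\,n^{o(1)}$. This would give
\[
 e(G_\infty)=\left(\frac12+o(1)\right)\left(\frac{(r-2)\aut(H)}{2s(s-1)}\log n\right)^{1/(s-1)}n^2p.
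\]
For triangles this was proved by Fiz Pontiveros, Griffiths and Morris~\cite{FGM} and by Bohman and Keevash~\cite{BK2}. Our proof looks at the process only while $q(t)\ge n^{-\eps/4}$, and gives a much larger constant. In view of Theorem~\ref{th2}, one may also ask how much an adversary can gain by taking over at step $m$, as a function of $\mu$.

For hypergraphs, Bennett and Bohman~\cite{BB} proved the analogue of the lower bound of~\cite{BK}, and K\"uhn, Osthus and Taraz~\cite{KOT} gave upper bounds that match it up to logarithmic factors, under some conditions on the forbidden hypergraph. The construction in Section~\ref{sec_couple} uses only the two bounds in \eqref{reg} and the separation of the family, so the main task in extending our result would be to find the right analogue of Section~\ref{sec_sep}.

Finally, Theorem~\ref{thcouple} is a one-sided comparison, and is restricted to separated families. It would be interesting to know for which larger families of subgraphs $G_m$ can be compared with an independent model, and whether a comparison in the other direction is possible.

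\end{document}
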